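\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\nH}{\nabla_H}
\newcommand{\dH}{\operatorname{div}_H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}

\begin{document}

\title[Orthotropic diffusion in Carnot groups]{Gradient estimates for orthotropic nonlinear diffusion equations in Carnot groups}
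\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of parabolic orthotropic $p$-Laplace equations in a Carnot group of homogeneous dimension $N$ have locally bounded horizontal gradient for every $p>1$ with $p\ge \frac{2N}{N+2}$. For smaller $p>1$ this is true exactly for the locally bounded solutions. The result was known in the Heisenberg group for $2\le p\le4$. In that group we also show that the vertical derivative is locally bounded for $p<4$, and need not be a measure for $p>4$. For the $p$-Laplacian we obtain H\"older continuity of the horizontal gradient in every Carnot group.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $\G$ be a Carnot group of homogeneous dimension $N$, with horizontal gradient $\nH u=(X_1u,\dots,X_mu)$. Given an open set $\Om\subset\G$, $T>0$ and $1<p<\infty$, we consider the equation
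\begin{equation}\label{eq}
\p_tu=\dH\big(A(\nH u)\big)\quad\text{in } Q:=\Om\times(0,T).
\end{equation}
Our model is the orthotropic field
\begin{equation}\label{model}
A=Df,\qquad f(\xi)=\frac1p\sum_{k=1}^b\Big(\sum_{i\in J_k}\xi_i^2\Big)^{\frac p2},
\end{equation}
where $J_1,\dots,J_b$ is a partition of $\{1,\dots,m\}$. In the Heisenberg group $\Hn$, the pairs $J_k=\{k,k+n\}$ give the equation studied by Circelli \cite{Ci}. A single block gives the $p$-Laplacian, and singletons give the operator $\sum_iX_i(|X_iu|^{p-2}X_iu)$.

More generally, we allow any continuous $A:\R^m\to\R^m$ such that, for some $L\ge1$ and $\theta\ge\max\{2,p\}$ and all $\xi\neq\zeta$,
\begin{equation}\label{structure}
|A(\xi)|\le L|\xi|^{p-1},\qquad
\langle A(\xi)-A(\zeta),\xi-\zeta\rangle\ge L^{-1}(|\xi|+|\zeta|)^{p-\theta}|\xi-\zeta|^\theta .
\end{equation}
The fields \eqref{model} satisfy this with $\theta=\max\{2,p\}$. For $\lambda,r>0$ we write
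\[
Q^\lambda_r=Q^\lambda_r(x_0,t_0):=B(x_0,r)\times(t_0-\lambda^{2-p}r^2,t_0].
\]

\begin{mainthm}
Let $1<p<\infty$, let $A$ satisfy \eqref{structure}, and let $u$ be a weak solution to \eqref{eq}. If $p<\frac{2N}{N+2}$, assume also that $u\in L^s_\loc(Q)$ for some $s>\frac{N(2-p)}p$. Then
\[
\nH u\in L^\infty_\loc(Q,\R^m).
\]
Moreover, let $Q^\lambda_{2r}\Subset Q$. If $p>\frac{2N}{N+2}$, then
\begin{equation}\label{est1}
\|\nH u\|_{L^\infty(Q^\lambda_r)}\le c\,\lambda\max\bigg\{1,\Big(\fint_{Q^\lambda_{2r}}\Big|\frac{\nH u}\lambda\Big|^pdxdt\Big)^{\frac1\kappa}\bigg\},
\end{equation}
where $\kappa=\min\{2,\frac{p(N+2)}2-N\}$. If $p<2$, $s\ge1$ and $\kappa_s:=\frac{p(N+s)}2-N>0$, then
\begin{equation}\label{est2}
\|\nH u\|_{L^\infty(Q^\lambda_r)}\le c\,\lambda\max\bigg\{1,\Big(\fint_{Q^\lambda_{2r}}\Big|\frac{u}{\lambda r}\Big|^sdxdt\Big)^{\frac1{\kappa_s}}\bigg\}.
\end{equation}
The constant $c$ depends only on $\G,p,\theta,L$, and in \eqref{est2} also on $s$.
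\end{mainthm}

For $p<\frac{2N}{N+2}$ an extra assumption is necessary, because there are weak solutions that are not locally bounded (Proposition \ref{unbounded}). For $p>2$ and $\mu=\lambda^{2-p}$, inequality \eqref{est1} is the estimate of \cite{Ci}, on cylinders of height $\mu r^2$.

In the range $2\le p\le4$ it is also shown in \cite{Ci} that $\p_tu$ and the vertical derivative $Zu$ belong to $L^q_\loc$ for all $q<\infty$. The first property persists for $p>4$, while the second does not.

\begin{thmA}
Let $A$ be given by \eqref{model} and let $u$ be as in the Main Theorem.
\begin{enumerate}
\item[(i)] If $p\ge2$, then $\p_tu\in L^\infty_\loc((0,T),L^q_\loc(\Om))$ for every $q<\infty$.
\item[(ii)] Let $\G=\Hn$. If $1<p<4$, then $Zu\in L^\infty_\loc(Q)$. If $p\ge4$, then $u$ is locally H\"older continuous in the vertical variable with every exponent smaller than $\frac p{2p-4}$.
\item[(iii)] Let $\G=\Hn$ and $p>4$. There is a weak solution whose vertical derivative is not a Radon measure, and which is not locally H\"older continuous in the vertical variable with any exponent larger than $\frac p{2p-4}$.
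\end{enumerate}
\end{thmA}

For the $p$-Laplacian, which is the equation of \cite{Ci} when $n=1$, we can go further.

\begin{thmB}
Let $\G$ be any Carnot group, $1<p<\infty$ and $A(\xi)=|\xi|^{p-2}\xi$. If $u$ is as in the Main Theorem, then $\nH u$ is locally H\"older continuous in $Q$, with an exponent depending only on $\G$ and $p$. In particular, $p$-harmonic functions in $\G$ have locally H\"older continuous horizontal gradient.
\end{thmB}

Parabolic gradient estimates in $\Hn$ were obtained by Capogna, Citti and Garofalo \cite{CCG} for non-degenerate equations. Capogna, Citti and Zhong \cite{CCZ} then treated degenerate equations of $p$-Laplace type for $2\le p\le 4$, also allowing a dependence on $x$ that we do not consider. The orthotropic case, in the same range, is the subject of \cite{Ci}. Both \cite{CCZ} and \cite{Ci} conjecture the gradient bound for all $1<p<\infty$ (for bounded solutions, in \cite{CCZ}). The Main Theorem confirms this for the parabolic $p$-Laplacian and for the orthotropic equation. In Euclidean space, the orthotropic result for $p\ge2$ is due to Bousquet, Brasco, Leone and Verde \cite{BBLV}, and the theory of the $p$-Laplacian is presented in \cite{DB}.

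For the stationary $p$-Laplace equation, H\"older continuity of the horizontal gradient is due to Zhong \cite{Zh} and Mukherjee and Zhong \cite{MZ} in $\Hn$, and to Citti and Mukherjee \cite{CM} in step two. In Carnot groups of arbitrary step we know only of the results of Capogna \cite{Ca} for quadratic growth, and of Domokos and Manfredi \cite{DM} for non-degenerate equations with $p$ close to $2$. The stationary orthotropic equation with blocks $\{k,k+n\}$ in $\Hn$ was treated for $p\ge2$ by Circelli, Citti and Clop \cite{CCC}. Stationary solutions are locally bounded \cite{CDG}, so our results apply to them for every $p>1$.

We leave open the higher integrability of $\p_tu$ for $p<2$, the boundedness of $Zu$ at $p=4$, and the continuity of the gradient when \eqref{model} has more than one block.

\bigskip

The proofs in \cite{CCZ,Ci} differentiate the equation and require an integral bound for $Zu$. By Theorem A no such bound exists for $p>4$. We instead compare $u$ with its left translates, which solve the same equation. If the increment $u(xg)-u(x)$ is truncated at the level $\frac1K\sup|u(\cdot\,g^K)-u|$, then the truncation vanishes somewhere on each chain $x,xg,\dots,xg^{K-1}$. This gives a Poincar\'e inequality at the small scale of the chain. Combined with a Caccioppoli inequality at a much larger scale, it shows that the truncation is smaller than the Lipschitz bound by a power of the ratio of the two scales.

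Left and right translations differ by a commutator. Descending through the layers of $\G$, we find that increments in the non-horizontal directions decay faster than linearly. It follows that horizontal difference quotients with step $h$ exceed those with step $2h$ only by a summable error.

Several ingredients come from earlier work. Difference quotients taken layer by layer, starting from the center, appear in \cite{Ca}, and second differences along the center in \cite{Do}. Iterating estimates for powers of differences is a technique used in \cite{BLS} for the fractional $p$-Laplacian. The intrinsic cylinders are DiBenedetto's \cite{DB}. The time rescaling used for Theorem A(i) goes back to B\'enilan and Crandall \cite{BC}.

\bigskip

Section \ref{S:prelim} fixes the notation, and Section \ref{S:approx} constructs approximating solutions with bounded gradient. Section \ref{S:cacc} contains the basic estimate for increments. It is applied to the non-horizontal directions in Section \ref{S:vertical} and to the horizontal ones in Section \ref{S:lip}. The Main Theorem, Theorem A and Theorem B are proved in Sections \ref{S:main}, \ref{S:A} and \ref{S:B}, respectively.

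\section{Preliminaries}\label{S:prelim}

\subsection{Carnot groups}

We refer to \cite{BLU} for the following facts. The Lie algebra of $\G$ is stratified as $V_1\oplus\dots\oplus V_\iota$, the left invariant fields $X_1,\dots,X_m$ form an orthonormal basis of $V_1$, and $N=\sum_jj\dim V_j$. We denote the identity by $e$ and the dilations by $\delta_r$. Lebesgue measure in exponential coordinates is invariant under left and right translations. In $\Hn$ we have $m=2n$, $N=2n+2$, and $V_2$ is spanned by $Z=[X_i,X_{i+n}]$.

Let $d$ be the Carnot--Carath\'eodory distance, $\|g\|=d(e,g)$ and $B_r=B(e,r)$. The norm $\|\cdot\|$ is symmetric and subadditive, and $\|\exp\sum_jY_j\|$ is comparable to $\sum_j|Y_j|^{1/j}$ for $Y_j\in V_j$. Put
\[
\G_j=\exp(V_j\oplus\dots\oplus V_\iota),\qquad \G_{\iota+1}=\{e\},\qquad [g,x]=g^{-1}x^{-1}gx.
\]
For $g\in\G_j$ and $x\in\G$ we have
\begin{equation}\label{comm}
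gx=xg\,[g,x],\qquad [g,x]\in\G_{j+1},\qquad \|[g,x]\|\le2\|g\|+2\|x\|.
\end{equation}
Since $g^K=\exp(K\log g)$, we also have
\begin{equation}\label{power}
\|g^K\|\le cK^{\frac12}\|g\|\qquad\text{for } g\in\G_2,\ K\in\mathbb N .
\end{equation}
Integration along a geodesic from $e$ to $g$, together with the right invariance of the measure, gives
\begin{equation}\label{transl}
\|v(\cdot\,g)-v\|_{L^q(B_\rho)}\le\|g\|\,\|\nH v\|_{L^q(B_{\rho+\|g\|})},\qquad1\le q\le\infty .
\end{equation}
The space $HW^{1,p}(\Om)$ consists of the $v\in L^p(\Om)$ with $\nH v\in L^p(\Om,\R^m)$. We use the Poincar\'e inequality on balls and the Sobolev inequality in their standard forms \cite{Je,CDG}.

\subsection{Weak solutions}

A weak solution to \eqref{eq} is a function
\[
u\in L^p_\loc((0,T),HW^{1,p}_\loc(\Om))\cap C((0,T),L^2_\loc(\Om))
\]
that satisfies \eqref{eq} in the sense of distributions. For $p\ge2$ the continuity in time is automatic. Test functions depending on the solution are justified, as usual, by Steklov averages. Constants $c$ depend only on $\G,p,\theta,L$ and on the exponents fixed in each statement.

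If $u$ is a weak solution and $M,\rho>0$, then
\begin{equation}\label{scaling}
v(x,t)=\frac1{M\rho}\,u\big(x_0\,\delta_\rho x,\ t_0+M^{2-p}\rho^2t\big)
\end{equation}
solves the equation with field $M^{1-p}A(M\,\cdot)$. This field satisfies \eqref{structure} with the same constants, and it equals $A$ if $M=1$ or if $A$ is given by \eqref{model}. We write $Q_r(x_0,t_0)=Q^1_r(x_0,t_0)$. From now on $Q_r$ stands for $Q_r(e,0)$.

\begin{dfn}
A \emph{normalized solution} in a cylinder is a weak solution in its interior with $|\nH u|\le1$ almost everywhere.
\end{dfn}

For $|\xi|,|\zeta|\le1$, condition \eqref{structure} gives
\begin{equation}\label{unit}
|A(\xi)|\le L,\qquad |\xi-\zeta|^\theta\le c\,\langle A(\xi)-A(\zeta),\xi-\zeta\rangle .
\end{equation}
On each block of the model field, the map $a\mapsto|a|^{p-2}a$ satisfies
\begin{gather*}
\langle|a|^{p-2}a-|b|^{p-2}b,a-b\rangle\ge c^{-1}(|a|+|b|)^{p-2}|a-b|^2,\\
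\big||a|^{p-2}a-|b|^{p-2}b\big|\le c(|a|+|b|)^{p-2}|a-b|.
\end{gather*}
Summing over the blocks, we get \eqref{structure} with $\theta=\max\{2,p\}$. With $\nu=\min\{2,p\}$ and $\nu'=\nu/(\nu-1)$, we also get
\begin{equation}\label{coco}
|A(\xi)-A(\zeta)|^{\nu'}\le c\,\langle A(\xi)-A(\zeta),\xi-\zeta\rangle\qquad\text{for }|\xi|,|\zeta|\le1 .
\end{equation}
Throughout the paper, $\nu=\min\{2,p\}$ for the model field, and $\nu=1$ for a general field, for which \eqref{coco} is not used.

\begin{lemma}\label{cont}
A normalized solution in $Q_1$ has a continuous representative, and for $(x,t),(\hat x,\hat t)\in Q_{3/4}$,
\[
|u(x,t)-u(\hat x,\hat t)|\le c\big(d(x,\hat x)+|t-\hat t|^{\frac12}\big).
\]
\end{lemma}

\begin{proof}
The bound in space follows from \eqref{transl}. Let $\rho=|t-\hat t|^{1/2}/8$, and test the equation between $t$ and $\hat t$ with a nonnegative $\phi\in C_c^\infty(B(x,\rho))$ such that $\int\phi=1$ and $\int|\nH\phi|\le c/\rho$. This gives $|u(x,t)-u(x,\hat t)|\le2\rho+cL|t-\hat t|/\rho$.
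\end{proof}

We also need the following standard fact \cite[Lemma 6.1]{Gi}.

\begin{lemma}\label{iter}
Let $\phi\ge0$ be bounded on $[a,b]$, and suppose that
\[
\phi(\rho)\le\tfrac12\phi(\rho')+C_1(\rho'-\rho)^{-\gamma}+C_2\qquad\text{for }a\le\rho<\rho'\le b.
\]
Then $\phi(a)\le c(\gamma)\big(C_1(b-a)^{-\gamma}+C_2\big)$.
\end{lemma}

\section{An approximating equation}\label{S:approx}

We regularize neither the field nor the geometry. Instead we extend the solution to the whole group and smooth the resulting right-hand side.

Let $\V=\{v\in L^2(\G):\nH v\in L^p(\G,\R^m)\}$, with norm $\|v\|_2+\|\nH v\|_p$. This space is separable and reflexive, and it embeds in $L^p_\loc(\G)$ (by the Poincar\'e inequality if $p>2$). The operator $v\mapsto-\dH A(\nH v)$ from $\V$ to $\V'$ is monotone and hemicontinuous. It has growth $p-1$ and is coercive with respect to the seminorm $\|\nH v\|_p$.

Let $I=(t_1,t_2)$. By \cite[Proposition III.4.1]{Sh}, for every $v_0\in L^2(\G)$ and $\F\in L^{p'}(I,\V')$ the problem
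\begin{equation}\label{cauchy}
\p_tv-\dH A(\nH v)=\F,\qquad v(\cdot,t_1)=v_0,
\end{equation}
has a unique solution $v\in L^p(I,\V)\cap C(\bar I,L^2(\G))$.

The following comparison principle holds. Let $v,\hat v$ correspond to data $(v_0,\F)$ and $(\hat v_0,\hat\F)$, where $\F,\hat\F$ are bounded functions with bounded support, and let $a,b\ge0$. Then
\begin{equation}\label{comparison}
v_0-\hat v_0\le a,\quad \F-\hat\F\le b\quad\Longrightarrow\quad v-\hat v\le a+b(t-t_1).
\end{equation}
To see this, test the difference of the equations with $(v-\hat v-a'-b(t-t_1))_+$, where $a'>a$, and use monotonicity.

\begin{lemma}\label{approx}
Let $u$ be a weak solution to \eqref{eq}, with $B_{4r}\Subset\Om$ and $I\Subset(0,T)$. There are weak solutions $u_k$ to \eqref{eq} in $B_{3r}\times I$ with the following properties.
\begin{enumerate}
\item[(a)] For each $k$, $u_k$ and $\nH u_k$ are bounded in $B_{3r}\times I$.
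\item[(b)] $u_k\to u$ in $L^2(B_{3r}\times I)$, and $(\nH u_k)_k$ is bounded in $L^p(B_{3r}\times I)$.
\item[(c)] If $p<2<s$ and $u(\cdot,t_1)\in L^s(B_{4r})$, then $(u_k)_k$ is bounded in $L^s(B_{2r}\times I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(B_{4r})$ equal to $1$ near $\overline{B_{3r}}$. Then $\tilde u=\eta u$ solves \eqref{cauchy} with $\F=\dH F+F_0$, where
\[
F=\eta A(\nH u)-A(\nH\tilde u),\qquad F_0=-\langle A(\nH u),\nH\eta\rangle .
\]
Both $F$ and $F_0$ belong to $L^{p'}$ and are supported in $B_{4r}\setminus\overline{B_{3r}}$. Approximating them in $L^{p'}$, we find $\F_k\in C_c^\infty((B_{4r}\setminus\overline{B_{3r}})\times I)$ with $\F_k\to\F$ in $L^{p'}(I,\V')$. Choose $v_{0,k}\in C_c^\infty(\G)$ converging to $\tilde u(\cdot,t_1)$ in $L^2$, and also in $L^s$ in case (c). Let $u_k$ solve \eqref{cauchy} with these data. It solves \eqref{eq} in $B_{3r}\times I$.

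Testing with $u_k$ shows that the sequence is bounded in $L^p(I,\V)$. By monotonicity,
\[
\sup_I\|u_k-\tilde u\|_2^2\le\|v_{0,k}-\tilde u(\cdot,t_1)\|_2^2+2\|\F_k-\F\|_{L^{p'}(I,\V')}\|u_k-\tilde u\|_{L^p(I,\V)}\to0 .
\]
This proves (b).

Comparison with $0$ shows that $u_k$ is bounded. For $Y$ in the Lie algebra, the left translate $u_k(\exp(\e Y)x,t)$ solves \eqref{cauchy} with the translated data. These differ from the original data by at most $C(k,Y)|\e|$. By \eqref{comparison}, every right invariant derivative of $u_k$ is bounded. Each $X_i$ is a combination of right invariant fields with smooth coefficients, so (a) follows.

For (c), take $\zeta\in C_c^\infty(B_{3r})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{2r}$, and put $a=ps/(2-p)$. Testing with $|u_k|^{s-2}u_k\zeta^a$ and using Young's inequality, we obtain
\[
\frac d{dt}\int|u_k|^s\zeta^a\,dx\le C\int|u_k|^{s+p-2}\zeta^{a-p}\,dx\le C\int_{B_{3r}}\big(1+|u_k|^s\zeta^a\big)\,dx,
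\]
with $C$ independent of $k$. Gronwall's lemma concludes the proof.
\end{proof}

\section{A Caccioppoli-type inequality for the difference of two solutions}\label{S:cacc}

In this section $u_1,u_2$ are normalized solutions for the same field $A$, and
\[
W=(u_1-u_2)_+.
\]

\begin{lemma}\label{cacc}
Let $u_1,u_2$ be normalized in $Q_{\rho'}$, with $W\le1$. If $0<\rho<\rho'\le\rho+1$ and $q\ge1$, then
\[
\iint_{Q_\rho}W^{q-1}|\nH W|^\theta\,dxdt\le\frac c{(\rho'-\rho)^2}\iint_{Q_{\rho'}}W^{q-1+\nu}\,dxdt .
\]
\end{lemma}

\begin{proof}
Let $0\le\eta\le1$ be a Lipschitz function equal to $1$ on $Q_\rho$ and vanishing near the parabolic boundary of $Q_{\rho'}$, with $|\nH\eta|^2+|\p_t\eta|\le c(\rho'-\rho)^{-2}$. Put $G=A(\nH u_1)-A(\nH u_2)$. We test the difference of the equations with $W^q\eta^2$ and discard the nonnegative term at the final time:
\[
q\iint W^{q-1}\langle G,\nH W\rangle\eta^2\le2\iint W^q|G|\,\eta|\nH\eta|+\iint W^{q+1}|\p_t\eta| .
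\]
Since $W\le1$ and $\nu\le2$, we have $W^{q+1}\le W^{q-1+\nu}$.

If $\nu=1$, we bound $|G|$ by $2L$. If $\nu>1$, Young's inequality and \eqref{coco} give, on $\{W>0\}$,
\[
2W|G|\,\eta|\nH\eta|\le\tfrac12\langle G,\nH W\rangle\eta^2+cW^\nu|\nH\eta|^\nu ,
\]
where we used $\eta^{\nu'}\le\eta^2$. The first term is absorbed. In both cases the claim follows from \eqref{unit}.
\end{proof}

From now on we fix $\sigma>0$ such that
\begin{equation}\label{sigma}
(1+\sigma)(\theta-\nu)<\theta .
\end{equation}
Except in Section \ref{S:A}, one can take $\sigma=1/\theta$.

\begin{lemma}\label{decay}
Let $u_1,u_2$ be normalized in $Q_R$. Let $g\in\G$ and $K\in\mathbb N$ satisfy $r:=K\|g\|\le R/8$, and assume that
\begin{equation}\label{chain}
\min_{0\le i<K}W(xg^i,t)=0\qquad\text{for every }(x,t)\in Q_{R/2}.
\end{equation}
Then
\[
\sup_{Q_{R/8}}W\le c\,r\Big(\frac rR\Big)^\sigma .
\]
\end{lemma}

\begin{proof}
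By \eqref{scaling} with $M=1$ we may take $R=1$. Since $|\nH W|\le2$, condition \eqref{chain} gives $W\le2r\le1$ in $Q_{1/2}$. Put $q_j=\nu+j(\theta-\nu)$. By \eqref{sigma} we can fix an integer $J$ with
\begin{equation}\label{J}
J\theta\ge(1+\sigma)(q_J+N+2).
\end{equation}
If $r\ge1/(8J)$, the bound $W\le2r$ is already sufficient. We therefore assume $r<1/(8J)$, and we set $\rho_j=\frac12-\frac j{4J}$ for $0\le j\le J$.

Fix $j<J$ and let $\Psi=W^{q_{j+1}/\theta}$. By \eqref{chain},
\[
\Psi(x,t)\le\sum_{i=0}^{K-2}|\Psi(xg^{i+1},t)-\Psi(xg^i,t)|\qquad\text{in }Q_{1/2}.
\]
The right invariance of the measure and \eqref{transl} then give, for almost every $t\in(-\rho_{j+1}^2,0]$,
\[
\|\Psi(\cdot,t)\|_{L^\theta(B_{\rho_{j+1}})}\le r\,\|\nH\Psi(\cdot,t)\|_{L^\theta(B_{\rho_{j+1}+r})} .
\]
We have $|\nH\Psi|^\theta=cW^{q_j-\nu}|\nH W|^\theta$ and $\rho_{j+1}+r\le\rho_j-\frac1{8J}$. Lemma \ref{cacc}, with $q=q_j-\nu+1$, thus yields
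\[
\iint_{Q_{\rho_{j+1}}}W^{q_{j+1}}\,dxdt\le c\,r^\theta\iint_{Q_{\rho_j}}W^{q_j}\,dxdt .
\]
After $J$ steps we obtain $\iint_{Q_{1/4}}W^{q_J}\le c\,r^{J\theta}$.

Let $(x_0,t_0)\in Q_{1/8}$ and suppose $w:=W(x_0,t_0)>0$. By Lemma \ref{cont}, $W\ge w/2$ on a cylinder $Q_{w/c}(x_0,t_0)\subset Q_{1/4}$. Hence $w^{q_J+N+2}\le c\,r^{J\theta}$, and \eqref{J} gives $w\le c\,r^{1+\sigma}$.
\end{proof}

We now apply this to increments of a single solution. We write
\[
\omega(g;S)=\sup_{(x,t)\in S}|u(xg,t)-u(x,t)| .
\]

\begin{prop}\label{increment}
Let $u$ be normalized in $Q_{2R}$, and let $g\in\G$ and $K\in\mathbb N$ satisfy $r:=K\|g\|\le R/8$. Put
\[
E=\sup_{(x,t)\in Q_R}|u(gx,t)-u(xg,t)|.
\]
Then
\[
|u(g,0)-u(e,0)|\le\frac1K\,\omega(g^K;Q_R)+E+c\,r\Big(\frac rR\Big)^\sigma .
\]
\end{prop}

\begin{proof}
Let $k=\frac1K\omega(g^K;Q_R)+E$. The functions $u_1(x,t)=u(gx,t)$ and $u_2=u+k$ are normalized solutions in $Q_R$. For $(x,t)\in Q_{R/2}$ and $0\le i<K$ we have $(xg^i,t)\in Q_R$. Therefore
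\begin{align*}
\sum_{i=0}^{K-1}(u_1-u_2)(xg^i,t)&\le\sum_{i=0}^{K-1}\big(u(xg^{i+1},t)-u(xg^i,t)\big)+KE-Kk\\
&=u(xg^K,t)-u(x,t)-\omega(g^K;Q_R)\le0 .
\end{align*}
At least one summand on the left is nonpositive, so \eqref{chain} holds. Lemma \ref{decay}, evaluated at $(e,0)$, gives $u(g,0)-u(e,0)\le k+cr(r/R)^\sigma$. The opposite bound follows in the same way with $u_1=u$ and $u_2(x,t)=u(gx,t)+k$.
\end{proof}

\section{An estimate in the non-horizontal directions}\label{S:vertical}

The next result controls the term $E$ in Proposition \ref{increment}. It takes the place of the integrability of $Zu$.

\begin{prop}\label{gain}
There is $\alpha=\alpha(\G,\theta)>0$ with the following property. If $u$ is normalized in $Q_\rho(x_0,t_0)$, $g\in\G_2$ and $\|g\|\le\rho/2$, then
\begin{equation}\label{gain1}
|u(x_0g,t_0)-u(x_0,t_0)|\le c\,\|g\|\Big(\frac{\|g\|}\rho\Big)^\alpha .
\end{equation}
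\end{prop}

\begin{proof}
We prove the statement for $g\in\G_j$, with an exponent $\alpha_j>0$, by descending induction on $j=\iota+1,\dots,2$. For $j=\iota+1$ it is trivial, and we set $\alpha_{\iota+1}=1$.

Assume that it holds for $\G_{j+1}$, and let $g\in\G_j$ with $j\ge2$. By \eqref{scaling} we may take $(x_0,t_0)=(e,0)$ and $\rho=1$. Put $h=\|g\|$. Since $|u(g,0)-u(e,0)|\le h$, it suffices to consider small $h>0$. Define
\[
a=\frac{\alpha_{j+1}}{2(1+\alpha_{j+1})},\qquad b=\frac{a\sigma}{2(1+\sigma)},\qquad R=h^{1-a},\qquad K=\lceil h^{-b}\rceil .
\]
Then $r=Kh\le2h^{1-b}\le R/8$ for small $h$, because $b<a$. We estimate the three terms in Proposition \ref{increment}.

By \eqref{transl} and \eqref{power},
\[
\frac1K\,\omega(g^K;Q_R)\le\frac{\|g^K\|}K\le cK^{-\frac12}h\le c\,h^{1+\frac b2}.
\]
Next let $(x,t)\in Q_R$. By \eqref{comm}, $gx$ is obtained from $xg$ by right multiplication with an element of $\G_{j+1}$ of norm at most $4R$. The induction hypothesis in $Q_{1/2}(xg,t)\subset Q_1$ gives
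\[
E\le cR^{1+\alpha_{j+1}}=c\,h^{1+\frac{\alpha_{j+1}}2}.
\]
Finally,
\[
r(r/R)^\sigma\le c\,h^{1-b+(a-b)\sigma}=c\,h^{1+\frac{a\sigma}2}.
\]
The statement follows with $\alpha_j=\frac12\min\{b,\alpha_{j+1},a\sigma\}$.
\end{proof}

\section{Uniform Lipschitz estimate for approximating solutions}\label{S:lip}

For a unit vector $X\in V_1$ we put
\[
D(h,\rho)=h^{-1}\omega(\exp(hX);Q_\rho).
\]

\begin{prop}\label{horizontal}
There are $\beta>0$ and $h_0\in(0,\frac18)$, depending only on $\G$ and $\theta$, such that every normalized solution in $Q_1$ satisfies
\[
\|Xu\|_{L^\infty(Q_{1/4})}\le D(h,\tfrac12)+c\,h^\beta\qquad\text{for }0<h\le h_0 .
\]
\end{prop}

\begin{proof}
Let $a=\frac\alpha{2(1+\alpha)}$, $R=h^{1-a}$ and $g=\exp(hX)$, so that $\|g\|=h$. Let $\rho\le\frac12$ and $(x_0,t_0)\in Q_\rho$. For small $h$ we apply Proposition \ref{increment}, with $K=2$, to $u(x_0x,t_0+t)$.

By \eqref{comm} and Proposition \ref{gain}, $E\le cR^{1+\alpha}=ch^{1+\alpha/2}$. Moreover $Q_R(x_0,t_0)\subset Q_{\rho+R}$ and $r(r/R)^\sigma\le ch^{1+a\sigma}$. We divide by $h$ and take the supremum over $(x_0,t_0)$. With $\beta=\min\{\alpha/2,a\sigma\}$, this gives
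\begin{equation}\label{dyadic}
D(h,\rho)\le D(2h,\rho+h^{1-a})+c\,h^\beta .
\end{equation}
The coefficient of $D$ on the right is exactly $1$, so \eqref{dyadic} can be iterated indefinitely. Take $h_0$ so small that $\sum_{i\ge1}(2^{-i}h_0)^{1-a}\le\frac14$. Then, for $h\le h_0$ and every $j$,
\[
D(2^{-j}h,\tfrac14)\le D(h,\tfrac12)+c\sum_{i=1}^j(2^{-i}h)^\beta\le D(h,\tfrac12)+c\,h^\beta .
\]
The difference quotients converge to $Xu$ in the sense of distributions as $j\to\infty$, and the claim follows.
\end{proof}

\begin{cor}\label{half}
There is $\e_0=\e_0(\G,p,\theta,L)>0$ such that, if $u$ is normalized in $Q_1$ and
\[
\min\big\{\|u\|_{L^1(Q_1)},\|\nH u\|_{L^1(Q_1)}\big\}\le\e_0,
\]
then $|\nH u|\le\frac12$ almost everywhere in $Q_{1/4}$.
\end{cor}

\begin{proof}
Fix $h\le h_0$ such that $ch^\beta\le\frac14$ in Proposition \ref{horizontal}, and let $w(x,t)=u(x\exp(hX),t)-u(x,t)$. The triangle inequality or \eqref{transl} gives $\|w\|_{L^1(Q_{5/8})}\le2\e_0$. By Lemma \ref{cont}, $w$ has a modulus of continuity in $Q_{5/8}$ that is independent of $u$ and $X$. Hence $|w|\le h/4$ in $Q_{1/2}$ if $\e_0$ is small enough. Thus $\|Xu\|_{L^\infty(Q_{1/4})}\le\frac12$ for every unit vector $X\in V_1$.
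\end{proof}

\begin{thrm}\label{apriori}
Estimates \eqref{est1} and \eqref{est2} hold, in the stated ranges of $p$ and $s$, for every weak solution with $\nH u\in L^\infty_\loc(Q,\R^m)$.
\end{thrm}

\begin{proof}
By \eqref{scaling} we may assume $\lambda=r=1$ and $(x_0,t_0)=(e,0)$. Put $\phi(\rho)=\|\nH u\|_{L^\infty(Q_\rho)}$. For $1\le\rho<\rho'\le2$ let
\[
\ell=\rho'-\rho,\qquad M=\max\{\phi(\rho'),1\},\qquad \varrho=\ell\min\{1,M^{\frac{p-2}2}\}.
\]
We have $\varrho\le\ell$ and $M^{2-p}\varrho^2\le\ell^2$. Hence $Q^M_\varrho(x_1,t_1)\subset Q_{\rho'}$ for every $(x_1,t_1)\in Q_\rho$. The rescaling $v$ of $u$ on this cylinder, given by \eqref{scaling}, is normalized in $Q_1$.

With $\mathcal I=\iint_{Q_2}|\nH u|^p$, a change of variables gives
\[
\iint_{Q_1}|\nH v|^p\le M^{-2}\varrho^{-N-2}\mathcal I=M^{-\kappa}\ell^{-N-2}\mathcal I .
\]
Suppose that $M^\kappa\ge c_1\ell^{-N-2}\mathcal I$, where $c_1$ is a large constant. Then H\"older's inequality and Corollary \ref{half} give $|\nH u|\le M/2$ in $Q^M_{\varrho/4}(x_1,t_1)$. Since $(x_1,t_1)$ is arbitrary, $\phi(\rho)\le M/2$. In the opposite case, $\phi(\rho)\le M\le(c_1\ell^{-N-2}\mathcal I)^{1/\kappa}$. In both cases
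\[
\phi(\rho)\le\tfrac12\phi(\rho')+\tfrac12+c\,(\rho'-\rho)^{-\frac{N+2}\kappa}\mathcal I^{\frac1\kappa},
\]
and Lemma \ref{iter} yields \eqref{est1}.

If $p<2$, then $M\varrho=\ell M^{p/2}$ and $M^{2-p}\varrho^2=\ell^2$. Therefore
\[
\iint_{Q_1}|v|^s\le(M\varrho)^{-s}\varrho^{-N}\ell^{-2}\iint_{Q_2}|u|^s=M^{-\kappa_s}\ell^{-s-N-2}\iint_{Q_2}|u|^s .
\]
The same argument now gives \eqref{est2}.
\end{proof}

\section{Local Lipschitz regularity for solutions}\label{S:main}

\subsection{Proof of the Main Theorem}

\subsubsection*{Step 1: The critical exponent}
We first show, by De Giorgi's iteration, that $u$ is locally bounded if $p=\frac{2N}{N+2}$. After scaling, assume $Q_2\Subset Q$. For $k\ge1$ put
\[
\rho_j=1+2^{-j},\qquad v_j=\big(u-k(2-2^{-j})\big)_+,
\]
\[
y_j(t)=\int_{B_{\rho_j}}v_j^2\,dx,\qquad Y_j=\int_{-\rho_j^2}^0y_j\,dt .
\]
Where $v_{j+1}>0$ we have $v_j\ge2^{-j-1}$, so $v_{j+1}^p\le2^{j+1}v_j^2$. Let $\eta$ be a standard cut-off function between $Q_{\rho_{j+1}}$ and $Q_{\rho_j}$. Testing with $v_{j+1}\eta^2$ gives
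\[
\sup_t\int v_{j+1}^2\eta^2\,dx+\iint|\nH(v_{j+1}\eta^2)|^p\le c\,4^j\iint_{Q_{\rho_j}}\big(v_{j+1}^p+v_{j+1}^2\big)\le c\,8^jY_j .
\]
The Sobolev exponent $\frac{Np}{N-p}$ equals $2$. Hence, on $(-\rho_{j+1}^2,0]$, both $\sup y_{j+1}$ and $\int y_{j+1}^{p/2}\,dt$ are at most $c\,8^jY_j$. It follows that
\[
Y_{j+1}\le(\sup y_{j+1})^{1-\frac p2}\int y_{j+1}^{\frac p2}\,dt\le(c\,8^jY_j)^{2-\frac p2}.
\]
Here $2-\frac p2>1$, and $Y_0\to0$ as $k\to\infty$. For large $k$ we thus have $Y_j\to0$, that is, $u\le2k$ in $Q_1$. The same argument applies to $-u$.

\subsubsection*{Step 2: Passage to the limit}
By Step 1 and the hypothesis, whenever $p\le\frac{2N}{N+2}$ we have $u\in L^s_\loc(Q)$ for some $s>\frac{N(2-p)}p\ge2$. For this $s$ we have $\kappa_s>0$.

Fix $(x_0,t_0)\in Q$. After a left translation, $x_0=e$. Choose $r$ and $I=(t_1,t_2)\Subset(0,T)$ such that $B_{4r}\Subset\Om$ and $[t_0-4r^2,t_0]\subset I$. If $p\le\frac{2N}{N+2}$, choose $t_1$ so that $u(\cdot,t_1)\in L^s(B_{4r})$.

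Let $u_k$ be given by Lemma \ref{approx}. By part (a), Theorem \ref{apriori} applies to $u_k$ in $Q_{2r}(e,t_0)$. If $p>\frac{2N}{N+2}$ we use \eqref{est1} and part (b), and otherwise we use \eqref{est2} and part (c). In either case $\|\nH u_k\|_{L^\infty(Q_r(e,t_0))}$ is bounded independently of $k$. Since $u_k\to u$ in $L^2$, the gradient $\nH u$ is bounded in $Q_r(e,t_0)$. The interiors of such cylinders cover $Q$, so $\nH u\in L^\infty_\loc(Q,\R^m)$.

\subsubsection*{Step 3: The estimates}
Theorem \ref{apriori} now applies to $u$ itself and gives \eqref{est1} and \eqref{est2}.\qed

\subsection{The subcritical range}

By Lemma \ref{cont}, a solution with locally bounded gradient is locally bounded. The next example therefore shows that the threshold $\frac{2N}{N+2}$ is sharp.

\begin{prop}\label{unbounded}
Let $A$ be given by \eqref{model} and let $1<p<\frac{2N}{N+2}$. For some $T>0$ there is a weak solution in $\G\times(0,T)$ that is unbounded near $e$ at every time.
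\end{prop}

\begin{proof}
Let $U$ solve \eqref{cauchy} with $t_1=0$, $\F=0$ and a nonzero, nonnegative datum in $C_c^\infty(\G)$. Then $U\ge0$. By continuity in $L^2$, there is $T>0$ such that $U(\cdot,t)\not\equiv0$ for $t\le T$. The functions
\[
U_r(x,t)=r^{-\frac p{2-p}}U(\delta_{1/r}x,t)
\]
solve the same equation. We have $\|U_r(\cdot,0)\|_2^2=Cr^{N-\frac{2p}{2-p}}$, and this exponent is positive. Thus $u_0=\sum_{k\ge1}U_{2^{-k}}(\cdot,0)$ belongs to $L^2(\G)$. By \eqref{comparison}, the solution with datum $u_0$ lies above every $U_{2^{-k}}$. Letting $k\to\infty$ proves the claim.
\end{proof}

\section{The time derivative and the vertical derivative}\label{S:A}

We prove Theorem A, so $A$ is given by \eqref{model}. By the Main Theorem and \eqref{scaling}, for (i) and (ii) it suffices to consider a normalized solution in $Q_1$ with $u(e,0)=0$, and to obtain estimates in $Q_{1/4}$. Note that $|u|\le c$ in $Q_{3/4}$ by Lemma \ref{cont}.

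\subsection{Proof of Theorem A(i)}

For $p=2$ the equation is the subelliptic heat equation, and $u$ is smooth by H\"ormander's theorem \cite{Ho}. Let $p>2$, $q\ge2$ and $0<\tau\le\frac18$. For $\frac14\le\rho\le\frac12$ put
\[
\phi(\rho)=\sup\big\{\|u(\cdot,t)-u(\cdot,t-\tau')\|_{L^q(B_\rho)}:\ -\rho^2<t\le0,\ 0\le\tau'\le\tau\big\}.
\]
Given $\rho<\rho'\le\frac12$, let $\ell=\rho'-\rho$ and $T_0=\e\ell^2$, with $\e\in(0,1)$ to be chosen. Fix $t$ and $\tau'$ as in the definition of $\phi(\rho)$. If $\tau'\ge T_0$, the norm in question is at most $c\le c\tau/T_0$.

Suppose that $\tau'<T_0$. Put $t_1=t-T_0>-(\rho')^2$, and define $\lambda\in(0,1]$ by $\lambda^{p-2}=1-\tau'/T_0$. Then $1-\lambda\le c\tau/T_0$. By homogeneity,
\[
u_\lambda(x,s)=\lambda\,u\big(x,t_1+\lambda^{p-2}(s-t_1)\big),\qquad t_1\le s\le t,
\]
is a normalized solution. The difference $w=u-u_\lambda$ satisfies
\begin{equation}\label{shift}
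\Big|w(x,s)-\Big(u(x,s)-u\big(x,s-\tau'\tfrac{s-t_1}{T_0}\big)\Big)\Big|\le\frac{c\,\tau}{T_0}\qquad\text{for }x\in B_{1/2}.
\end{equation}
We test the equation for $w$ with $|w|^{q-2}w\eta^2$, where $\eta=\eta(x)$ is a cut-off function between $B_\rho$ and $B_{\rho'}$. By \eqref{coco}, with $\nu=2$, and Young's inequality,
\[
\|w(\cdot,t)\|^q_{L^q(B_\rho)}\le\|w(\cdot,t_1)\|^q_{L^q(B_{\rho'})}+c\,\e\sup_{t_1\le s\le t}\|w(\cdot,s)\|^q_{L^q(B_{\rho'})} .
\]
Choose $\e$ so that $c\,\e\le2^{-q}$. Using \eqref{shift} in all three terms, we obtain
\[
\phi(\rho)\le\tfrac12\phi(\rho')+c\,\tau(\rho'-\rho)^{-2}.
\]
Lemma \ref{iter} gives $\phi(\frac14)\le c\tau$. Since $\tau$ is arbitrary, (i) follows.\qed

\subsection{Proof of Theorem A(ii)}

Let $g=\exp(hZ)$ with $h>0$, so that $\|g\|=ch^{1/2}$, and write $\omega(h,\rho)=\omega(g;Q_\rho)$. Since $g$ is central, $E=0$ in Proposition \ref{increment}. We apply that proposition at every point of $Q_\rho$, $\rho\le\frac12$, with $K=2$ and $R=h^\e$, where $0<\e<\frac12$. For $h\le h_1$ small enough,
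\[
\frac{\omega(h,\rho)}h\le\frac{\omega(2h,\rho+h^\e)}{2h}+c\,h^{\beta-1},\qquad\beta=\frac{1+\sigma}2-\e\sigma .
\]
We decrease $h_1$ so that $\sum_{i\ge0}(2^{-i}h_1)^\e\le\frac14$, and iterate until the step exceeds $h_1$. If $\beta\ne1$, this gives
\[
\omega(h,\tfrac14)\le c\,h+c\,h\sum_{j\ge0:\,2^jh\le h_1}(2^jh)^{\beta-1}\le c\,h^{\min\{\beta,1\}}.
\]
By \eqref{sigma}, $\beta$ can be taken arbitrarily close to $\frac\theta{2(\theta-\nu)}$. This number is $\frac1{2-p}$ for $p<2$, is infinite for $p=2$, and is $\frac p{2p-4}$ for $p>2$. It exceeds $1$ exactly when $p<4$, and (ii) follows.\qed

\subsection{Proof of Theorem A(iii)}

Let $\gamma=\frac p{p-2}\in(1,2)$. We first construct a compactly supported solution. Let $\psi(x)=1-|x|^2$, where $|x|$ is the Euclidean norm in exponential coordinates, and let
\[
\Phi=\e(1+t)\psi_+^\gamma\qquad\text{for }0\le t\le1.
\]
Since $(\gamma-1)(p-1)=\gamma+1$, we have
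\[
A(\nH\Phi)=\big(\e\gamma(1+t)\big)^{p-1}\psi_+^{\gamma+1}A(\nH\psi).
\]
The field $A$ is of class $C^1$. Hence $|\dH A(\nH\Phi)|\le c\,\e^{p-1}\psi_+^\gamma\le\p_t\Phi$ for small $\e$.

Let $U$ solve \eqref{cauchy} on $I=(0,1)$, with $\F=0$ and datum $\Phi(\cdot,0)$. By \eqref{comparison}, $0\le U\le\Phi$. Thus $U$ is supported in $\{|x|\le1\}$, and $\int U(x,t)\,dx$ is a positive constant. By the Main Theorem and Lemma \ref{cont}, $U$ is continuous.

Fix $R_0$ such that $\{|x|\le3\}\subset B_{R_0}$. A nonzero function with compact support cannot satisfy $ZU=0$. Hence there is $\varphi\in C_c^\infty(B_{R_0}\times I)$ with $|\varphi|\le1$ and $c_0:=\iint U\,Z\varphi>0$.

Take pairwise disjoint balls $D_j$, of radii $\varrho_j$, that shrink to the point $e$. Since $\gamma<2$, we can choose $r_j\le\varrho_j/(4R_0)$ such that $\varrho_j^Nr_j^{\gamma-2}\ge j$. By a maximal packing argument, $D_j$ contains $n_j\ge c^{-1}(\varrho_j/r_j)^N$ pairwise disjoint balls $B(x_{ij},R_0r_j)$. Define
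\[
u(x,t)=\sum_j\sum_{i=1}^{n_j}r_j^\gamma\,U\big(\delta_{1/r_j}(x_{ij}^{-1}x),t\big).
\]
Each term is a solution, the supports are disjoint, and $\sum_jn_jr_j^N<\infty$. The series therefore converges in $L^p(I,HW^{1,p}(\Hn))\cap C(\bar I,L^2(\Hn))$, and $u$ is a weak solution.

The functions $\varphi_j(x,t)=\sum_i\varphi(\delta_{1/r_j}(x_{ij}^{-1}x),t)$ satisfy $|\varphi_j|\le1$ and are supported in a fixed compact subset of $\Hn\times I$. However,
\[
\iint u\,Z\varphi_j\,dxdt=c_0\,n_jr_j^{N+\gamma-2}\ge c^{-1}c_0\,j\to\infty .
\]
So $Zu$ is not a Radon measure.

Finally, choose $(x_*,t_*)$ with $U(x_*,t_*)>0$. The point $x_*\exp(2Z)$ lies in $B_{R_0}$, and $U$ vanishes there. Thus $u(\cdot,t_*)$ changes by $r_j^\gamma U(x_*,t_*)$ along a vertical segment of length $2r_j^2$ in $D_j$. This excludes every H\"older exponent larger than $\frac\gamma2=\frac p{2p-4}$.\qed

\section{H\"older continuity of the gradient for the $p$-Laplacian}\label{S:B}

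In this section $A(\xi)=|\xi|^{p-2}\xi$. Proposition \ref{gain} shows that at small scales a solution almost depends on the first layer only. We use this to compare it with a Euclidean solution.

Let $B'_r$ denote Euclidean balls in $\R^m$. We need the following form of the DiBenedetto--Friedman theorem \cite[Chapter IX, Theorem 1.1]{DB}, valid for all $p>1$. There is $\alpha_0=\alpha_0(m,p)>0$ such that every weak solution of $\p_tv=\operatorname{div}A(\nabla v)$ in $B'_{3/4}\times(-\frac12,0]$ with $|v|+|\nabla v|\le M$ satisfies
\begin{equation}\label{DF}
\|\nabla v(\cdot,0)\|_{C^{\alpha_0}(B'_{1/2})}\le c(m,p,M).
\end{equation}

We write exponential coordinates as $x=(x',y)$, with $x'\in\R^m$ corresponding to $V_1$. We may assume $\iota\ge2$. The projection $x\mapsto x'$ is a homomorphism that maps $B_r$ onto $B_r'$, and its fibers are the cosets of $\G_2$. For fixed $x$, the map $g\mapsto gx$ from $\G_2$ onto the fiber through $x$ is triangular in these coordinates and has Jacobian $1$. For functions $\psi$ with compact support in $y$,
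\begin{equation}\label{fiber}
\nabla_{x'}\int\psi\,dy=\int\nH\psi\,dy .
\end{equation}

\subsection{Proof of Theorem B}

By the Main Theorem and \eqref{scaling}, we may assume that $u$ is normalized in $Q_1$. Fix $(x_0,t_0)\in Q_{1/2}$ and, for small $R>0$, put
\[
U(x,t)=R^{-1}\big(u(x_0\,\delta_Rx,t_0+R^2t)-u(x_0,t_0)\big).
\]
This is a normalized solution in $Q_{1/(2R)}$. Below, $\gamma>0$ denotes an exponent depending only on $\G$ and $p$, which may decrease from line to line.

\subsubsection*{Step 1: Averaging along the fibers}
Fix a smooth, compactly supported function $\chi=\chi(y)\ge0$ with $\int\chi\,dy=1$. Fix $R_0\ge1$ such that $S:=B_1'\times\operatorname{supp}\chi\subset B_{R_0}$.

Let $g\in\G_2$ with $\|g\|\le2R_0$. Since $gx=x(x^{-1}gx)$ and $x^{-1}gx\in\G_2$, Proposition \ref{gain} gives
\begin{equation}\label{flat}
|U(gx,t)-U(x,t)|\le cR^\alpha\qquad\text{in }Q_{R_0+1}.
\end{equation}
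We apply Lemma \ref{cacc}, with $q=1$, to $U(gx,t)$ and $U(x,t)$ in both orders. This yields
\[
\iint_{Q_{R_0}}|(\nH U)(gx,t)-\nH U(x,t)|\,dxdt\le cR^\gamma .
\]
Two points of $S$ on the same fiber differ by left multiplication with such an element $g$. Integrating in $g$, we therefore obtain
\[
\int_{-1}^0\int_S|\nH U-\bar\xi|\,dxdt\le cR^\gamma,\qquad\text{where }\bar\xi(x',t)=\int\nH U\,\chi\,dy .
\]

Let $\bar U(x',t)=\int U\chi\,dy$. By \eqref{flat}, $|U-\bar U|\le cR^\alpha$ for $x\in S\cup B_1$ and $-1<t\le0$. By \eqref{fiber} we have $\int\nH\chi\,dy=0$ and
\[
\nabla\bar U=\bar\xi+\int(U-\bar U)\nH\chi\,dy .
\]
Hence $|\bar U|+|\nabla\bar U|\le c$, and $\nH U-\nabla\bar U$ has norm at most $cR^\gamma$ in $L^1(S\times(-1,0))$. Since $A$ is H\"older continuous on bounded sets, the bounded function $G=A(\nH U)-A(\nabla\bar U)$ satisfies
\[
\|G\|_{L^{p'}(S\times(-1,0))}\le cR^\gamma.
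\]
Testing the equation for $U$ with functions of the form $\varphi(x',t)\chi(y)$, we find
\begin{equation}\label{averaged}
\p_t\bar U=\operatorname{div}\big(A(\nabla\bar U)+F\big)-F_0\qquad\text{in }B_1'\times(-1,0).
\end{equation}
Here $F=\int G\chi\,dy$ and $F_0=\int\langle G,\nH\chi\rangle\,dy$ have $L^{p'}$ norms at most $cR^\gamma$.

\subsubsection*{Step 2: Comparison with a Euclidean solution}
Let $v$ solve $\p_tv=\operatorname{div}A(\nabla v)$ in $B_1'\times(-1,0)$, with $v=\bar U$ on the parabolic boundary. It exists by \cite[Proposition III.4.1]{Sh}, and $|v|\le c$ by the maximum principle. We subtract \eqref{averaged}, test with $w=v-\bar U$, and use the Poincar\'e inequality:
\[
\sup_t\|w(\cdot,t)\|_2^2+\iint\langle A(\nabla v)-A(\nabla\bar U),\nabla w\rangle\le cR^\gamma\|\nabla w\|_p .
\]
Since $\nabla\bar U$ is bounded, the integral is at least $c^{-1}\|\nabla w\|_p^p-c$. Thus $\|\nabla w\|_p\le c$. The integral is also nonnegative, so $\|w(\cdot,0)\|_2\le cR^\gamma$.

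By the Main Theorem in $\R^m$, $|\nabla v|\le c$ in $B'_{3/4}\times(-\frac12,0]$, so \eqref{DF} applies. Moreover $w(\cdot,0)$ is Lipschitz in $B'_{1/2}$, and its $L^2$ bound gives $|w(\cdot,0)|\le cR^\gamma$ in $B'_{1/4}$. Let $P$ be the first order Taylor polynomial of $v(\cdot,0)$ at $0$. Then
\[
|U(x,0)-P(x')|\le c\big(R^\gamma+\e^{1+\alpha_0}\big)\qquad\text{for }x\in B_\e,\quad\e\le\tfrac14 .
\]

\subsubsection*{Step 3: Conclusion}
Choose $\e=R^{\gamma/(1+\alpha_0)}$ and put $r=\e R$. Then $R\,\e^{1+\alpha_0}=r^{1+\beta}$ for some $\beta=\beta(\G,p)>0$. Scaling back, for every small $r$ we find an affine function $P_r$ on $\R^m$ such that
\[
|u(x_0x,t_0)-P_r(x')|\le c\,r^{1+\beta}\qquad\text{for }x\in B_r .
\]
The slopes of $P_r$ and $P_{r/2}$ differ by at most $cr^\beta$. Along dyadic radii they therefore converge to a vector $\xi(x_0,t_0)$, and for small $\|x\|$,
\begin{equation}\label{taylor}
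|u(x_0x,t_0)-u(x_0,t_0)-\langle\xi(x_0,t_0),x'\rangle|\le c\,\|x\|^{1+\beta}.
\end{equation}
In particular, $\xi=\nH u$ in $Q_{1/2}$.

Let $(x_1,t_1)\in Q_{1/2}$ be such that $\rho=d(x_0,x_1)+|t_0-t_1|^{1/2}$ is small. Put $r=\rho^{1/(1+\beta)}\ge\rho$ and $g=\exp(rX_i)$. By Lemma \ref{cont}, the increments
\[
u(x_1g,t_1)-u(x_1,t_1)\qquad\text{and}\qquad u(x_1g,t_0)-u(x_1,t_0)
\]
differ by at most $c\rho$. We expand the first by \eqref{taylor} at $(x_1,t_1)$, and the second by \eqref{taylor} at $(x_0,t_0)$. This gives
\[
r\,|X_iu(x_1,t_1)-X_iu(x_0,t_0)|\le c\,(r^{1+\beta}+\rho)=2c\,r^{1+\beta}.
\]
Hence $\nH u$ is H\"older continuous with exponent $\beta/(1+\beta)$ with respect to the parabolic distance.

Finally, a $p$-harmonic function is locally bounded \cite{CDG}, so it is a time-independent solution to which the above applies.\qed

\end{document}
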